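\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Constant mean curvature in rank one]{Constant mean curvature hypersurfaces in symmetric spaces of non-compact type and rank one}
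\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact horospherically convex hypersurface of constant mean curvature in a complex, quaternionic or Cayley hyperbolic space is a geodesic sphere. Convexity can be replaced by an explicit first order condition. The proof rests on a new divergence identity for the map sending each point of a hypersurface to the center of a tangent sphere. At infinity, the same identity determines all smooth positive solutions of the Yamabe equation on the boundary of these spaces. This settles the octonionic case of a problem of Garofalo and Vassilev, and recovers the theorems of Jerison--Lee and Ivanov--Minchev--Vassilev by a single argument.
\end{abstract}

\subjclass[2020]{53C42, 53C35, 53C24, 35H20}
\keywords{Constant mean curvature, symmetric space, rank one, geodesic sphere, horospherical convexity, Yamabe equation}
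\maketitle

\section{Introduction}

A compact hypersurface of a Hadamard manifold is called horospherically convex if it bounds a domain that lies in the inner tangent horoball at each of its boundary points. Geodesic spheres have this property, and in a symmetric space of rank one they also have constant mean curvature. In this article we prove the converse.

\begin{theo}\label{th:convex}
In a symmetric space of non-compact type and rank one, every compact, connected, horospherically convex hypersurface of constant mean curvature is a geodesic sphere.
\end{theo}

Let us place this result in its context.

Symmetric spaces of non-compact type contain many complete hypersurfaces of constant mean curvature. There are even inhomogeneous isoparametric families, both in rank one~\cite{DD} and, by the work of Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez~\cite{DS}, in every such space of rank at least three. All these examples are non-compact. Compact ones are expected to be rigid: the survey~\cite[\S6, Problem~(6)]{DDS} asks for a proof that, in rank one, a compact embedded hypersurface of constant mean curvature is a geodesic sphere.

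For $\R H^n$ this is Alexandrov's theorem~\cite{Al}. His argument uses reflections in totally geodesic hypersurfaces, and the classical integral proofs, which go back to Jellett's theorem on star-shaped surfaces~\cite{Je}, use conformal vector fields that are not Killing. Neither tool exists in $\C H^n$, $\mathbb{H}H^n$ ($n\geq2$) or $\mathbb{O}H^2$. The closest results known to us concern $\C H^n$, and assume either that the hypersurface is Hopf~\cite{Mi} or that it has a continuous symmetry~\cite{FFR}.

We do not solve the problem for arbitrary embedded hypersurfaces. What we obtain is a counterpart of Jellett's theorem, valid in all these spaces and for every value of the mean curvature, with no assumption on symmetries, principal directions or stability.

\medskip
From now on $M$ is $\C H^n$, $\mathbb{H}H^n$ ($n\geq 2$) or $\mathbb{O}H^2$, with sectional curvature between $-4$ and $-1$. We put $(m,q)=(2n-2,1)$, $(4n-4,3)$ or $(8,7)$, respectively, and $Q=m+2q$. A geodesic sphere of radius $r$ has mean curvature
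\[
\mathcal{H}(r)=m\coth r+2q\coth 2r,
\]
which decreases from $\infty$ to $Q$. By comparison with an enclosing sphere, a compact connected hypersurface $\Sigma$ of constant mean curvature has mean curvature $\mathcal{H}(r)$ for a unique $r>0$ and a unique unit normal field $\nu$, our convention being that $\nu$ points outwards on spheres. The inner tangent horoball at $z\in\Sigma$ is the closure of the union of the balls of radius $\ell$ and center $\exp(-\ell\nu_z)$, $\ell>0$.

\begin{theo}\label{th:star}
Let $\Sigma$ be a compact, connected, immersed hypersurface of $M$ with constant mean curvature $\mathcal{H}(r)$. If its inner tangent horoballs contain a common ball of radius $\log\cosh r$, then $\Sigma$ is a geodesic sphere of radius $r$.
\end{theo}

This hypothesis involves only the tangent spaces of $\Sigma$. Since $\log\cosh r<r$, it holds on a $C^1$-neighborhood of the sphere. We will see that it also follows from horospherical convexity, so Theorem~\ref{th:star} implies Theorem~\ref{th:convex}.

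\medskip
In the limit $r\to\infty$ no additional hypothesis is needed. Identify the boundary at infinity of $M$ with the round unit sphere $\mathbb{S}\subset T_oM$. Let $\D$ be the horizontal distribution of its Hopf fibration, $\nabla_\D$ the horizontal gradient, and $\Delta_\D=\Div\nabla_\D$ the sub-Laplacian. For a unit vector $v$, let $b_v(x)=\lim_{\ell\to\infty}(d(x,\exp \ell v)-\ell)$ be its Busemann function.

\begin{theo}\label{th:yamabe}
Let $u$ be a smooth positive solution on $\mathbb{S}$ of the Yamabe equation
\begin{equation}\label{eq:yamabe}
-\frac{4}{m(Q-2)}\,\Delta_\D u+u=u^{\frac{Q+2}{Q-2}}.
\end{equation}
Then there is $x\in M$ such that $u(\zeta)=\exp\bigl(-\frac{Q-2}{2}\,b_\zeta(x)\bigr)$ for all $\zeta\in\mathbb{S}$.
\end{theo}

These functions are the well-known standard solutions. The Cayley transform turns~\eqref{eq:yamabe} into the Yamabe equation on the nilpotent Iwasawa group of $M$, for which Garofalo and Vassilev~\cite{GV} conjectured the uniqueness of the standard solutions and proved it under a partial symmetry assumption. For $\C H^n$, Theorem~\ref{th:yamabe} is due to Jerison and Lee~\cite{JL}, and for $\mathbb{H}H^n$ to Ivanov, Minchev and Vassilev~\cite{IMV}. For $\mathbb{O}H^2$ the energy minimizing solutions were determined in~\cite{CLZ}, and to our knowledge the classification of all solutions is new.

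\medskip
The three theorems come from one formula, Proposition~\ref{prop:identity}. We consider the map $\pi(z)=\exp(-r\nu_z)$, which is constant precisely on spheres of radius $r$. Given a function $F$ on $M$, the Laplacian of $F\circ\pi$ contains a term that is linear in $d\pi$, because spheres are not umbilical. We cancel it with two further divergences, and what remains is a quadratic form in $d\pi$. This strategy is modeled on those of Obata~\cite{Ob} and Jerison and Lee~\cite{JL}. The relation between large hypersurfaces of constant mean curvature and the Yamabe equation is familiar from the asymptotically real hyperbolic setting~\cite{MP}.

\section{Proof of the main theorems}

We first collect some standard facts on rank one spaces; see~\cite{CDKR} and~\cite[\S19]{Mo}. For a unit vector $v$, the operator $-R(\cdot,v)v$ on $v^\perp$ has eigenvalues $1$ and $4$, with eigenspaces $\D_v$ and $\V_v$ of dimensions $m$ and $q$. Note that $m\geq q+1$. The subspace $L_v=\R v\oplus\V_v$ is the complex, quaternionic or octonionic line through $v$, and $\Pi_v$ denotes the orthogonal projection onto it. For unit vectors $v$, $w$ at the same point, the law of cosines and its limit at infinity read
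\begin{align}
\cosh d(\exp \ell v,\exp \ell' w)&=|\cosh \ell\cosh \ell'\,v-\sinh \ell\sinh \ell'\,\Pi_vw|,\label{eq:cosines}\\
e^{b_v(\exp \ell w)}&=|\cosh \ell\,v-\sinh \ell\,\Pi_vw|.\label{eq:busemann}
\end{align}

Write $M=G/K$, with Cartan decomposition $\g{g}=\g{k}\oplus\g{p}$. Fix a unit vector $\nu\in\g{p}$ and drop it from the notation $\D_\nu$, $\V_\nu$, $L_\nu$. For $\xi\in\g{p}$ we put $\xi_0=\langle\xi,\nu\rangle$, and we denote by $\xi_\D$, $\xi_\V$, $\xi_L$ and $\xi^\top$ its projections onto $\D$, $\V$, $L$ and $\nu^\perp$. Define $\sk\colon\nu^\perp\to\g{k}$ by $\sk(X)=[X_\D,\nu]+\frac14[X_\V,\nu]$, so that $\sk(X)\nu=X$ in the isotropy representation. Then $\g{k}=\g{k}_0\oplus\sk(\nu^\perp)$, where $\g{k}_0$ is the centralizer of $\nu$.

For $T\in\V$, the formula $J_TX=\sk(X)T$ defines a skew-symmetric endomorphism of $\D$ with $J_T^2=-|T|^2$. Let $T_1,\dots,T_q$ be an orthonormal basis of $\V$, and $J_i=J_{T_i}$. The bracket relations between root spaces and the Jacobi identity give
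\[
\sk(X)X'=-\langle X,X'\rangle\nu-\sum_i\langle J_iX,X'\rangle T_i,\qquad \sk(T)T'=-\langle T,T'\rangle\nu,\qquad \sk(T)X=\tfrac12J_TX,
\]
for $X,X'\in\D$ and $T,T'\in\V$. Given an endomorphism $P$ of $\nu^\perp$, put $w(P)=\sum_iJ_i(PT_i)_\D$. If the $\D\D$-block of $P$ is symmetric, its product with each $J_T$ is traceless. In this case, summing the above relations over an orthonormal basis of $\nu^\perp$, we get
\begin{equation}\label{eq:trace}
\sum_e\langle\sk(Pe)\xi,e\rangle=\xi_0\tr P-\bigl\langle\xi,\,w(P)+\tfrac12w(P^*)\bigr\rangle\qquad\text{for all }\xi\in\g{p}.
\end{equation}

Finally, for $X\in L$ let $\Gamma_X=X_0+J_{X_\V}$, acting on $\D$. Then $\Gamma_X^*\Gamma_X=|X|^2$, and $\Gamma_X$ preserves every line contained in $\D$. The other lines are the graphs $\{X+\Gamma_XZ:X\in L\}$, $Z\in\D$. The line through $\gamma\in\g{p}$ corresponds to $Z=\Gamma_{\gamma_L}^*\gamma_\D/|\gamma_L|^2$. It follows (by continuity if $\gamma_L=0$) that the $LL$, $L\D$ and $\D\D$-blocks of $|\gamma|^2\Pi_\gamma$ are, respectively,
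\begin{equation}\label{eq:blocks}
|\gamma_L|^2\,\mathrm{id},\qquad X\mapsto\Gamma_X\Gamma_{\gamma_L}^*\gamma_\D,\qquad |\gamma_\D|^2\,\Pi_{\gamma_\D}.
\end{equation}

\subsection{The divergence identity}\label{subsec:identity}
Fix $r>0$ and put
\[
s=\sinh r,\quad c=\cosh r,\quad y=\tanh r,\quad \ep=\frac{1}{mc^2+q+1},\quad \theta=1-\ep,\quad\kappa=1+2\theta y^2.
\]
Let $\sS$, $\sC$ and $\sA$ be the operators on $\nu^\perp=\D\oplus\V$ that act on the two summands by the scalars
\[
\sS=(s,\,sc),\qquad \sC=(c,\,c^2+s^2),\qquad \sA=(1/s,\,\kappa/y).
\]
A sphere of radius $r$ has shape operator $\sC\sS^{-1}=(1/y,\,1/y+y)$.

In this subsection $\Sigma$ is an arbitrary hypersurface with unit normal field $\nu$, shape operator $\Sh=\nabla\nu$ and mean curvature $H=\tr\Sh$. Its tangent bundle splits as $\D\oplus\V$. We define
\[
B=\Sh-\sC\sS^{-1},\qquad \delta=\tr B=H-\mathcal{H}(r),\qquad \tau=\tr_\V B,\qquad U_i=(BT_i)_\D,
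\]
as well as $|U|^2=\sum_i|U_i|^2$, $W=w(B)=\sum_iJ_iU_i$ and $W_2=w(B^2)$. We denote by $B_\D$ the $\D\D$-block of $B$.

Choose locally a map $g\colon\Sigma\to G$ that carries the fixed vector $\nu\in\g{p}$ to the normal field. Then $g^{-1}dg(X)=X+\sk(\Sh X)+\varpi(X)$, where $\varpi$ takes values in $\g{k}_0$. The frame $g_r=g\Exp(-r\nu)$ lies over $\pi=\exp(-r\nu)$. We use $g$ and $g_r$ to identify both $T_zM$ and $T_{\pi(z)}M$ with $\g{p}$. Applying $\Ad(\Exp r\nu)$ we obtain
\[
g_r^{-1}dg_r(X)=-\sS BX+\sk(ZX)+\varpi(X),\qquad\text{where } Z=\sS^{-1}+\sC B.
\]
Hence $d\pi=-\sS B$. Moreover, $\nabla^0=d+\varpi$ preserves $\nu$, $\D$ and $\V$, and the Levi-Civita connection of $M$ equals $\nabla^0_X+\sk(\Sh X)$ along $\Sigma$, and $\nabla^0_X+\sk(ZX)$ along $\pi$.

\begin{lemma}\label{lemma:div}
We have $\Div B=\nabla H-yW$ and
\[
\Div W=\frac{mc^2+q}{sc}\,\tau+\Xi+\delta\Bigl(\tau-\frac{q}{sc}\Bigr),\quad\text{where }\ \Xi=\sum_i\tr\bigl((J_iB_\D)^2\bigr)-\tau^2+|U|^2-2|W|^2.
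\]
\end{lemma}

\begin{proof}
For a section $T$ of $\V$ we have $(\nabla_XT)_\D=J_T(\Sh X)_\D$. Thus, as distributions on $\Sigma$, $\V$ has mean curvature vector $W$ and $\D$ has mean curvature vector zero. Therefore the projection onto $\V$ has divergence $W$. Since $M$ is Einstein, the Codazzi equation gives $\Div\Sh=\nabla H$, and the first formula follows.

For the second one we use Walczak's formula~\cite{Wa}. Consider two complementary orthogonal distributions. Let $\sigma_j(X,X')$ be the normal component of $\nabla_XX'$ for sections $X,X'$ of the $j$-th one, and $H_j=\tr\sigma_j$. Then
\[
\Div(H_1+H_2)=K_{\mathrm{mix}}+\sum_{j=1,2}\Bigl(\sum_{e,e'}\langle\sigma_j(e,e'),\sigma_j(e',e)\rangle-|H_j|^2\Bigr),
\]
where $e,e'$ run over an orthonormal basis of the $j$-th distribution, and $K_{\mathrm{mix}}$ is the sum of the sectional curvatures of the planes spanned by one vector of each basis. In our case, the Gauss equation yields
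\[
K_{\mathrm{mix}}=-mq+\bigl(q/y+qy+\tau\bigr)\bigl(m/y+\delta-\tau\bigr)-|U|^2.
\]
The distribution $\V$ contributes $\sum_{i,j}\langle J_jU_i,J_iU_j\rangle-|W|^2=2|U|^2-2|W|^2$, and $\D$ contributes
\[
\sum_i\tr\bigl((J_i/y+J_iB_\D)^2\bigr)=-\frac{mq}{y^2}-\frac{2q}{y}(\delta-\tau)+\sum_i\tr\bigl((J_iB_\D)^2\bigr).
\]
Adding these expressions and using $1/y-y=1/(sc)$, we get the result.
\end{proof}

\begin{proposition}\label{prop:identity}
Let $F$ be a smooth function on $M$, and let $\xi$ and $h$ be its gradient and Hessian along $\pi$. Then the vector field $Y=B\sA\xi^\top+2\ep y\,\xi_0W$ on $\Sigma$ satisfies $\Div Y=\mathcal{E}-\Q$, where
\begin{align*}
\Q&=\tr(\sA h\sS B^2)+\xi_0\tr(\sA\sC B^2)-2(1+\theta)s\langle\xi,W_2\rangle
-2\ep y\bigl(\xi_0\Xi+\langle\sC\xi^\top-\sS(h\nu)^\top,BW\rangle\bigr),\\
\mathcal{E}&=\langle\nabla H,\sA\xi^\top\rangle-\xi_0\,\delta\Bigl(\frac1{s^2}-2\ep y\Bigl(\tau-\frac{q}{sc}\Bigr)\Bigr).
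\end{align*}
In the first trace, $h$ is compressed to $\nu^\perp$. In particular, if $\Sigma$ is compact and $H=\mathcal{H}(r)$, then $\int_\Sigma\Q=0$.
\end{proposition}

\begin{proof}
By the chain rule, $\nabla^0_X\xi=-h\sS BX-\sk(ZX)\xi$. Put $\eta=\sA\xi^\top$. Since $\sA$ is parallel for $\nabla^0$, we have
\[
\Div(B\eta)=\langle\Div B,\eta\rangle-\tr(\sA h\sS B^2)-\sum_e\langle\sk(ZB\sA e)\xi,e\rangle+\sum_e\langle\sk(\Sh Be)\eta,e\rangle .
\]
Both $ZB\sA=\sS^{-1}B\sA+\sC B^2\sA$ and $\Sh B=\sC\sS^{-1}B+B^2$ have symmetric $\D\D$-block, and
\begin{align*}
w(ZB\sA)&=\frac{\kappa}{y}\Bigl(\frac Ws+cW_2\Bigr), & w\bigl((ZB\sA)^*\bigr)&=\frac1s\Bigl(\frac{W}{sc}+(c^2+s^2)W_2\Bigr),\\
w(\Sh B)&=\frac Wy+W_2, & w\bigl((\Sh B)^*\bigr)&=\Bigl(\frac1y+y\Bigr)W+W_2.
\end{align*}
Moreover, $\tr(ZB\sA)=\delta/s^2+2\theta\tau/c^2+\tr(\sA\sC B^2)$. Thus, \eqref{eq:trace} and Lemma~\ref{lemma:div} give
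\begin{align*}
\Div(B\eta)={}&\langle\nabla H,\eta\rangle-\tr(\sA h\sS B^2)-\xi_0\Bigl(\frac{\delta}{s^2}+\frac{2\theta\tau}{c^2}+\tr(\sA\sC B^2)\Bigr)\\
&-\frac{2\ep y}{s}\langle\xi,W\rangle+2(1+\theta)s\langle\xi,W_2\rangle.
\end{align*}
On the other hand, $X(\xi_0)=-\langle h\nu,\sS BX\rangle+\langle\xi,ZX\rangle$, so
\[
\Div(\xi_0W)=\xi_0\Div W+\frac1s\langle\xi,W\rangle+\langle\sC\xi^\top-\sS(h\nu)^\top,BW\rangle.
\]
We multiply this equation by $2\ep y$, add it to the previous one, and insert the formula for $\Div W$. The multiples of $\langle\xi,W\rangle$ cancel. So do the constant multiples of $\xi_0\tau$, because $\ep(mc^2+q)=\theta$. The remaining terms are those in the statement.
\end{proof}

\subsection{The quadratic form}\label{subsec:form}
From now on we take $F=\frac12\cosh^2d$, where $d$ is the distance to a point $o\in M$. Let $\gamma$ be the vector field $\tanh d\,\nabla d$, evaluated along $\pi$. Then
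\[
|\gamma|<1,\qquad \xi=2F\gamma,\qquad h=2F\bigl(\mathrm{id}+|\gamma|^2\Pi_\gamma\bigr).
\]
We introduce the notation
\[
t=1+\frac{\gamma_0}{y},\quad\lambda=\gamma_L+y\nu,\quad \alpha=\tr_\D B^2,\quad\beta=\tr_\V B^2,\quad\Psi=|\gamma_\D|^2\tr(\Pi_{\gamma_\D}B^2).
\]
Observe that $\Psi\leq|\gamma_\D|^2\alpha$, and that $\Psi=|BX|^2+\sum_i|BJ_iX|^2$ for every $X\in L_{\gamma_\D}$ with $|X|=|\gamma_\D|$. Using~\eqref{eq:blocks}, we have
\begin{align*}
\frac{\tr(\sA h\sS B^2)}{2F}&=\alpha+\Psi+\kappa c^2(1+|\gamma_L|^2)\beta+2(1+\theta y^2)c\sum_i\langle BT_i,BJ_i\Gamma^*_{\gamma_L}\gamma_\D\rangle,\\
\tr(\sA\sC B^2)&=\frac{\alpha+\kappa(c^2+s^2)\beta}{y},\qquad\quad \langle\gamma,W_2\rangle=-\sum_i\langle BT_i,BJ_i\gamma_\D\rangle,
\end{align*}
and $(h\nu)^\top=2F\,\Gamma^*_{\gamma_L}\gamma_\D$. Since $(1+\theta)s=(1+\theta y^2)cy+\theta y/c$, we arrive at
\begin{equation}\label{eq:form}
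\frac{\Q}{2F}=t\alpha+\kappa\bigl(t+c^2|\lambda|^2\bigr)\beta+\Psi+E_0+E_1+E_2+E_3+E_4,
\end{equation}
where
\begin{gather*}
E_0=2(1+\theta y^2)c\sum_i\langle BT_i,BJ_i\Gamma^*_{\lambda}\gamma_\D\rangle,\\
E_1=\frac{2y}{c}\Bigl(\theta\sum_i\langle BT_i,BJ_i\gamma_\D\rangle-\ep c^2(1-y\gamma_0)\langle W,B\gamma_\D\rangle\Bigr),\\
E_2=-2\ep ys\langle W,BJ_{\gamma_\V}\gamma_\D\rangle,\qquad E_3=-2\ep y(c^2+s^2)\langle W,B\gamma_\V\rangle,\qquad E_4=-2\ep y\gamma_0\Xi.
\end{gather*}

The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:E0}
|E_0|\leq2(1+\theta y^2)c|\lambda|\sqrt{\beta\Psi},
\end{equation}
and also
\begin{equation}\label{eq:basic}
|W|^2\leq q|U|^2\leq q\beta,\qquad|\langle W,B\gamma_\V\rangle|\leq\tfrac12\sqrt{q-1}\,|\gamma_\V|\,\beta,\qquad|\Xi|\leq q(\alpha+\beta).
\end{equation}
For the middle estimate, take $T_1$ parallel to $\gamma_\V$ and note that $\langle W,U_1\rangle=\sum_{j\geq2}\langle J_jU_j,U_1\rangle$. For the last one, use $\tau^2\leq q|B_\V|^2$ and $\alpha+\beta=|B_\D|^2+2|U|^2+|B_\V|^2$, where $B_\V$ is the $\V\V$-block of $B$.

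\begin{lemma}\label{lemma:positive}
At any point where $B\neq0$ and
\begin{equation}\label{eq:region}
|\nu-\gamma_L|^2\leq(1+y)^2(1-|\gamma|^2),
\end{equation}
we have $\Q>0$.
\end{lemma}

\begin{proof}
Put $\omega=1-y^2=c^{-2}$ and $\rho^2=|\gamma_\D|^2+|\gamma_\V|^2$. Since $m\geq q+1$, we have
\begin{equation}\label{eq:epsilon}
\ep\leq\frac{\omega}{(q+1)(1+\omega)}\leq\frac14-\frac{y^2}{8},\qquad\text{and hence}\qquad\theta\geq\frac34,\quad\kappa\geq1+\frac32y^2+\frac14y^4.
\end{equation}

\emph{Step 1: the coefficient $t$ dominates $E_4$.} Inequality~\eqref{eq:region} implies
\[
\rho^2\leq\bigl(1+(1+y)^{-2}\bigr)(1-\gamma_0)(\gamma_0+\sigma),\qquad\text{where }\ \sigma=\frac{y(2+y)}{2+2y+y^2}<y.
\]
In particular, $\gamma_0\geq-\sigma$. Write
\[
t=t_0+\frac{\gamma_0+\sigma}{y},\qquad t_0=\frac{y(1+y)}{2+2y+y^2}\geq\frac25\,y.
\]
By~\eqref{eq:basic}, \eqref{eq:epsilon} and $q\leq7$, we have $|E_4|\leq x(\alpha+\beta)$ with $x=\frac74\,y|\gamma_0|\,\omega/(1+\omega)$.

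Assume first that $\gamma_0\leq0$. As $(1+(1+y)^{-2})(1+\sigma)=2$, we get $\rho^2\leq2(\gamma_0+\sigma)$, that is, $t\geq t_0+\rho^2/(2y)$. Moreover, $|\gamma_0|\leq\sigma$ gives
\[
x\leq\frac74\cdot\frac{y(1-y)(2+y)}{2-y^2}\,t_0\leq\frac7{10}\,t_0.
\]
The last inequality holds because
\[
5y^3+3y^2-10y+4=(y-0.64)^2(5y+9.4)+0.14976-0.016y>0.
\]
If instead $\gamma_0\geq0$, then $\rho^2\leq2(\gamma_0+\sigma)-2\gamma_0^2$, so $t\geq t_0+\rho^2/(2y)+\gamma_0^2/y$, whereas $x\leq\frac78y\gamma_0\leq\gamma_0^2/y+y^3/5\leq\gamma_0^2/y+\frac7{10}t_0$. In both cases we conclude that
\begin{equation}\label{eq:t}
t\geq\frac25\,y+\frac{\rho^2}{2y},\qquad t-x\geq\frac3{25}\,y+\frac{\rho^2}{2y}.
\end{equation}

\emph{Step 2: the remaining terms.} Completing the square with~\eqref{eq:E0}, we obtain
\[
\kappa c^2|\lambda|^2\beta+\Psi+E_0\geq-\frac{\theta^2y^4}{\kappa}\Psi\geq-\frac{y^2}{3}|\gamma_\D|^2\alpha.
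\]
We now use~\eqref{eq:basic} and~\eqref{eq:epsilon}, together with the elementary bounds
\[
\frac{\sqrt q}{q+1}\leq\frac12,\qquad\frac{\sqrt{q-1}}{q+1}\leq\frac1{2\sqrt2},\qquad\frac{\sqrt\omega}{1+\omega}\leq\frac12,\qquad\frac{\omega(1-\omega)}{(1+\omega)^2}\leq\frac18.
\]
Since $0<1-y\gamma_0<1+y^2$, the Cauchy--Schwarz inequality yields
\[
E_1^2\leq4y^2\omega\Bigl(1+\frac{(1+y^2)^2}{4(1+\omega)^2}\Bigr)\beta\Psi\leq4\mu|\gamma_\D|^2\alpha\beta,\qquad\text{where }\ \mu=y^2-y^4+\frac{(1+y^2)^2}{32}.
\]
Similarly,
\begin{align*}
|E_2|&\leq\frac{y^2}{2}|\gamma_\V||\gamma_\D|\sqrt{\alpha\beta}\leq\frac{|\gamma_\V|^2}{2y}\alpha+\frac{y^5}{8}|\gamma_\D|^2\beta,\\
|E_3|&\leq\frac{y}{\sqrt2}|\gamma_\V|\beta\leq\Bigl(\frac{|\gamma_\V|^2}{2y}+\frac{y^3}{4}\Bigr)\beta.
\end{align*}

\emph{Step 3: conclusion.} We insert these estimates into~\eqref{eq:form}, write $\kappa t-x=(t-x)+2\theta y^2t$, and apply~\eqref{eq:t} and~\eqref{eq:epsilon}. The terms in $|\gamma_\V|^2$ are absorbed by $\rho^2/(2y)$, and we are left with
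\begin{equation}\label{eq:final}
\frac{\Q}{2F}\geq(a_0+a_1|\gamma_\D|^2)\,\alpha+(d_0+d_1|\gamma_\D|^2)\,\beta-2|\gamma_\D|\sqrt{\mu\alpha\beta},
\end{equation}
with the positive coefficients
\[
a_0=\frac{3y}{25},\qquad a_1=\frac1{2y}-\frac{y^2}3,\qquad d_0=\frac{3y}{25}+\frac{7y^3}{20},\qquad d_1=\frac{2+3y^2}{4y}.
\]
Let $P=a_0d_1=\frac3{50}+\frac9{100}y^2$ and $P'=P-\frac2{25}y^4$. Then $0<P'\leq P$ and $a_1d_0\geq(\frac12-\frac13y^2)(\frac3{25}+\frac7{20}y^2)\geq P'$. Therefore
\[
(a_0+a_1|\gamma_\D|^2)(d_1|\gamma_\D|^2+d_0)\geq\bigl(\sqrt P+\sqrt{P'}\bigr)^2|\gamma_\D|^2\geq(P+3P')|\gamma_\D|^2.
\]
Finally, $800(P+3P'-\mu)=167-562y^2+583y^4$ is positive, since $281^2<167\cdot583$. Hence the right-hand side of~\eqref{eq:final} is a positive definite quadratic form in $(\sqrt\alpha,\sqrt\beta)$. As $\alpha+\beta=|B|^2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorems~\ref{th:convex} and~\ref{th:star}}
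Let $\Sigma$ be as in Theorem~\ref{th:star}, and let $o$ be the center of the common ball. The inner tangent horoball at $z$ is $\{b\leq0\}$, where $b=b_{-\nu_z}$. Thus, the hypothesis means that $b(o)\leq-\log c$. We have $b(\pi(z))=-r$, and the geodesic from $\pi(z)$ to $o$ starts in the direction of $-\gamma$. Applying~\eqref{eq:busemann} at $\pi(z)$, we get
\[
\frac{|\nu-\gamma_L|}{\sqrt{1-|\gamma|^2}}=e^{b(o)+r}\leq\frac{e^r}{c}=1+y.
\]
Hence \eqref{eq:region} holds at every point of $\Sigma$. By Proposition~\ref{prop:identity} and Lemma~\ref{lemma:positive}, $B$ vanishes identically. Then $d\pi=-\sS B=0$, so $\Sigma$ covers a geodesic sphere of radius $r$. As this sphere is simply connected, Theorem~\ref{th:star} is proved.

\medskip
We now deduce Theorem~\ref{th:convex}. By~\cite{Al} we may assume that the ambient space is not a real hyperbolic space. Let $\Sigma$ be horospherically convex with $H=\mathcal{H}(r)$, and let $o$ and $R$ be the center and radius of the smallest closed ball containing $\Sigma$. At a contact point we have $H\geq\mathcal{H}(R)$, so $R\geq r$.

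Fix $z\in\Sigma$ and put $b=b_{-\nu_z}$. Then $b-b(o)=b_v$ for some unit vector $v\in T_oM$. There is a contact point $\exp(Rw)$, $|w|=1$, with $\langle v,w\rangle\leq0$, since otherwise moving $o$ in the direction of $v$ would produce a smaller enclosing ball. As $b\leq0$ on $\Sigma$, formula~\eqref{eq:busemann} gives
\[
e^{-b(o)}\geq e^{b_v(\exp Rw)}\geq\cosh R-\sinh R\,\langle v,w\rangle\geq\cosh r.
\]
Thus, every inner tangent horoball contains the ball of radius $\log\cosh r$ around $o$, and Theorem~\ref{th:star} applies.

\subsection{The boundary at infinity and proof of Theorem~\ref{th:yamabe}}
Write $u=e^{(Q-2)f/2}$. Then~\eqref{eq:yamabe} becomes
\begin{equation}\label{eq:f}
\frac m2-\Delta_\D f-\frac{Q-2}{2}|\nabla_\D f|^2=\frac m2e^{2f}.
\end{equation}
For large $r$ we will apply Proposition~\ref{prop:identity}, with parameter $r$ and with $F$ as in \S\ref{subsec:form}, to the hypersurface $\Sigma_r$ parametrized by $z_r(\zeta)=\exp_o((r+f(\zeta))\zeta)$, $\zeta\in\mathbb{S}$. We put $\pi_r=\pi\circ z_r$. All estimates below are uniform in $\zeta$.

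In polar coordinates $(d,\zeta)$ around $o$, the metric of the sphere of radius $d$ is obtained from that of $\mathbb{S}$ by multiplying horizontal lengths by $\sinh d$ and vertical lengths by $\sinh d\cosh d$. The hypersurface $\Sigma_r$ is a level set of $\Phi=d-f$, with $\nu=\nabla\Phi/|\nabla\Phi|$. We have
\[
|\nabla\Phi|=1+2e^{-2d}|\nabla_\D f|^2+O(e^{-4d}),\qquad\Delta\Phi=Q+e^{-2d}(2m-4\Delta_\D f)+O(e^{-4d}).
\]
Both are smooth functions of $(e^{-2d},\zeta)$ up to $e^{-2d}=0$, so these expansions can be differentiated. It follows that
\[
H=\Div\frac{\nabla\Phi}{|\nabla\Phi|}=Q+4e^{-2d}\Bigl(\frac m2-\Delta_\D f-\frac{Q-2}2|\nabla_\D f|^2\Bigr)+O(e^{-4d}).
\]
Since $d=r+f$ on $\Sigma_r$ and $\mathcal{H}(r)=Q+2me^{-2r}+O(e^{-4r})$, equation~\eqref{eq:f} shows that $\delta=O(e^{-4r})$ in $C^1(\mathbb{S})$. In particular, $|\nabla H|=O(e^{-5r})$ in the metric of $\Sigma_r$.

The projection of $\nu$ onto the line through $\nabla d$ is $\nabla d+O(e^{-2r})$. Hence, \eqref{eq:cosines} applied at $z_r(\zeta)$ gives $\cosh d(o,\pi_r(\zeta))=\cosh f(\zeta)+O(1)$. So the maps $\pi_r$ take values in a fixed compact set, and $|\gamma|$ is bounded away from $1$.

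As $r\to\infty$ we have $y\to1$, $\kappa\to3$ and $\ep=O(c^{-2})$. Thus, by~\eqref{eq:basic}, the terms $\kappa t\beta,E_1,\dots,E_4$ in~\eqref{eq:form} are $o(1)(\alpha+c^2\beta)$. Moreover, $|E_0|\leq\frac32\Psi+\frac83c^2|\lambda|^2\beta$ by~\eqref{eq:E0}. Therefore
\[
\frac{\Q}{2F}\geq\Bigl(1+\gamma_0-\frac12|\gamma_\D|^2-o(1)\Bigr)\alpha+\Bigl(\frac13|\nu+\gamma_L|^2-o(1)\Bigr)c^2\beta.
\]
Now $1+\gamma_0-\frac12|\gamma_\D|^2\geq\frac12(1-|\gamma|^2)$ and $|\nu+\gamma_L|\geq1-|\gamma|$. Hence there is $C>0$ such that $\Q\geq C(\alpha+c^2\beta)$ for all large $r$. On the other hand, $|\tau|\leq\sqrt{q\beta}$ implies $\mathcal{E}=O(e^{-5r})(1+\beta)$. Since $\int_{\Sigma_r}\Q=\int_{\Sigma_r}\mathcal{E}$, the mean value of $\alpha+c^2\beta$ over $\Sigma_r$ is $O(e^{-5r})$. Consequently, the mean value of $|d\pi|^2=s^2(\alpha+c^2\beta)$ is $O(e^{-3r})$.

The normalized area measure of $\Sigma_r$ is uniformly equivalent to that of $\mathbb{S}$, and $dz_r$ maps horizontal unit vectors of $\mathbb{S}$ to vectors of length $O(e^r)$. We deduce that
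\[
\int_{\mathbb{S}}\bigl|d\pi_r\vert_\D\bigr|^2=O(e^{-r}).
\]
The horizontal distribution of $\mathbb{S}$ is bracket generating. By the subelliptic estimate of~\cite{Ho}, $\Delta_\D$ has discrete spectrum, and its kernel consists of the constants. We apply the resulting Poincar\'e inequality to the components of the uniformly bounded maps $\exp_o^{-1}\circ\,\pi_r$. It follows that, along a sequence $r\to\infty$, the maps $\pi_r$ converge almost everywhere to a constant $x\in M$. Since $d(z_r(\zeta),\pi_r(\zeta))=r$, for almost every $\zeta$ we obtain
\[
-f(\zeta)=d(z_r(\zeta),\pi_r(\zeta))-d(z_r(\zeta),o)\longrightarrow b_\zeta(x).
\]
By continuity, $f(\zeta)=-b_\zeta(x)$ for all $\zeta\in\mathbb{S}$. This concludes the proof of Theorem~\ref{th:yamabe}.

\end{document}
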